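\documentclass[a4paper, oneside]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}
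\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title{Tykhyy's bound on finite mapping class group orbits in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tykhyy's Conjecture, now a theorem of Bronstein--Maret, implies that a Zariski dense $\SL_2\C$ representation of a punctured sphere with finite mapping class group orbit has at most six non-central peripheral monodromies. We prove that a bound of this kind holds in every rank and every genus. For a connected semisimple group $G$ the bound is polynomial in $\dim G$, and a version of it applies to all linear representations. Together with a theorem of Landesman--Litt, this leaves only finitely many surfaces to consider for each $G$. We also construct Zariski dense finite orbits in $\SL_r\C$ with $2r+2$ punctures, which we conjecture to be the maximum.
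\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results and overview}
Let $\Sigma$ be a closed connected oriented surface with finitely many points removed. A representation $\rho\colon\pi_1\Sigma\to G$ is \emph{MCG-finite} if its conjugacy class has a finite orbit under the pure mapping class group $\PMod(\Sigma)$. When $\Sigma$ is a sphere and $G=\SL_2\C$, these representations are described by Tykhyy's Conjecture~\cite{Tyk}, whose proof was completed by Bronstein--Maret~\cite{BM}. The conjecture rests on one phenomenon: however many punctures there are, a Zariski dense MCG-finite representation is central around all but six of them. We show that this phenomenon persists for every semisimple group.

\begin{thmx}[Corollary~\ref{cor:dense}]\label{A}
Let $G$ be a non-trivial connected semisimple complex algebraic group and let $\Sigma$ have any genus. If $\rho\colon\pi_1\Sigma\to G$ is Zariski dense and MCG-finite, then $\rho$ has non-central monodromy around at most $50(\dim G)^{17}$ punctures.
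\end{thmx}

Nothing is assumed about the peripheral conjugacy classes. Landesman--Litt proved that the genus of $\Sigma$ is bounded as well~\cite{LLcan}. So, for each $G$, only finitely many surfaces carry a Zariski dense finite orbit without central peripheral monodromy.

Without Zariski density there is no such bound, because one can tensor with a representation that has finite image and as many punctures as one likes. The next statement takes this into account and has no hypothesis on the image.

\begin{thmx}[Theorem~\ref{thm:general}]\label{B}
Let $\Sigma$ have any genus and let $\rho\colon\pi_1\Sigma\to\GL_r\C$ be MCG-finite. Let $\fs$ be the Lie algebra of the Zariski closure of the image, modulo its solvable radical. The monodromy acts trivially on $\fs$ around all but at most $50(\dim\fs)^{17}$ punctures.
\end{thmx}

The bound has to grow with the rank.

\begin{thmx}[Theorem~\ref{thm:example}]\label{Cx}
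For every $r\geq 2$, the sphere with $2r+2$ punctures has a Zariski dense MCG-finite representation into $\SL_r\C$ with no central peripheral monodromy.
\end{thmx}

Let $N(r)$ be the largest number of punctures of a sphere that has a representation as in Theorem~\ref{Cx}. To our knowledge, $N(r)$ was not known to be finite for any $r\geq 3$. Our results give
\[
2r+2\leq N(r)\leq 50(r^2-1)^{17}.
\]
We have not optimized the exponent. For $r=2$ the upper bound is much weaker than the exact value $N(2)=6$ from~\cite{BM}, and we expect the lower bound to be the truth.

\begin{conj}\label{conj}
$N(r)=2r+2$ for every $r\geq 2$.
\end{conj}

We do not prove Conjecture~\ref{conj}, nor any upper bound that is linear in $r$.

\subsection{Ideas of the proofs}
The argument of~\cite{BM} is an induction based on the list of finite orbits for $4$-punctured spheres. No such list exists in higher rank, and our proof uses no classification. We work with the action on a semisimple Lie algebra $\g$. Assuming that there are too many punctures, we proceed in four steps.
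\begin{enumerate}
\item We find many disjoint discs in $\Sigma$ on each of which the monodromy is infinite and irreducible (Proposition~\ref{prop:spread}). A simple closed curve that separates two such discs has monodromy of finite order.
\item The traces of those curves cannot be deformed, and there are enough of them to determine the representation to first order. It is therefore rigid. Theorems of Mochizuki and Esnault--Groechenig then show that a Galois conjugate is a non-unitary variation of Hodge structures for every position of the punctures (Proposition~\ref{prop:rigid}).
\item For such a variation, almost all peripheral monodromies are \emph{slow}: their eigenvalues have positive real part (Proposition~\ref{prop:hodge}). This replaces the inequality between the peripheral angles of a Deroin--Tholozan representation that is used in~\cite{BM}.
\item A large supply of discs always produces a simple closed curve that is not slow (Proposition~\ref{prop:galois}). Otherwise, the Galois symmetries of roots of unity would force a false polynomial identity on a Zariski dense subgroup.
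\end{enumerate}
Turning many disjoint curves from (4) into punctures contradicts (3).

\subsection{Motivations and related works}

\subsubsection{Rank two}
Finite orbits for punctured spheres correspond to algebraic isomonodromic deformations~\cite{Cou}, so Theorem~\ref{A} is also a statement about algebraic solutions of Schlesinger systems. In rank two, Lisovyy--Tykhyy classified the finite orbits for four punctures~\cite{LT} and Tykhyy treated five~\cite{Tyk}. The bound of six punctures was proved by Diarra for pullback orbits~\cite{Dia}, by Lam--Landesman--Litt when some peripheral monodromy has infinite order~\cite{LLL}, and by Bronstein--Maret in the remaining cases. It is reported in~\cite{BM} that Deroin--Landesman--Litt--Tholozan independently proved Tykhyy's Conjecture for a large number of punctures. Positive genus was treated by Biswas--Gupta--Mj--Whang~\cite{BGMW}.

\subsubsection{Higher rank}
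Landesman--Litt proved that an MCG-finite representation of rank $r$ has finite image when the genus is at least $r^2$~\cite[Theorem~1.2.1]{LLcan}. This gives no information in smaller genus. Michel studied finite orbits of tuples of Euclidean reflections~\cite{Mic}. Recently, Bronstein--Le~Fils--Maret classified the fixed points of $\PMod(\Sigma)$ in $\PU(2,1)$ character varieties, and found that the irreducible ones have at most four non-trivial peripheral monodromies~\cite{BLM}. Theorem~\ref{A} covers orbits of any length.

\subsubsection{Origin of the methods}
Combining rigidity, integrality and the geometry of isomonodromic deformations is the strategy of Landesman--Litt~\cite{LLcan,LLgeo}, and Lemma~\ref{lem:gap} is theirs. Their estimates come from the genus, whereas ours have to come from the punctures. Step (1) is in the spirit of the Conway--Parker theorem for finite groups~\cite[Appendix]{FV}. Step (4) combines the Galois automorphisms used by Beukers--Smyth to find torsion points on curves~\cite{BS} with a linear version of the escape from subvarieties of Eskin--Mozes--Oh~\cite{EMO}.

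\subsection{Structure of the paper}
Section~\ref{sec:background} collects elementary lemmas. The examples are built in Section~\ref{sec:examples}, which is independent of the rest. Sections~\ref{sec:spread}--\ref{sec:galois} carry out the four steps above, and Section~\ref{sec:proof} assembles them.

\section{Background}\label{sec:background}

Throughout, $\g$ is a non-zero complex semisimple Lie algebra of dimension $D\geq 3$, and $\Inn(\g)$ is the identity component of $\Aut(\g)$. Field automorphisms of $\C$ act on $\Aut(\g)$ through matrix entries in a Chevalley basis. This defines the \emph{Galois conjugates} of a representation into $\Aut(\g)$.

\subsection{Tuples and blocks}
A system of \emph{geometric generators} of $\pi_1\Sigma$ is a standard system of peripheral loops $c_1,\dots,c_n$ and handle loops $a_j,b_j$, with the relation $c_1\cdots c_n\prod_j[a_j,b_j]=1$. The \emph{tuple} of $\rho$ is $(g_1,\dots,g_n)=(\rho(c_1),\dots,\rho(c_n))$. The \emph{Hurwitz moves}
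\[
(x,y)\mapsto(xyx^{-1},x),\qquad (x,y)\mapsto(y,y^{-1}xy)
\]
on adjacent entries are changes of geometric generators. They exchange two entries, keeping whichever one we like and conjugating the other.

A \emph{block} is a non-empty string of consecutive entries. Its punctures lie in a disc whose boundary monodromy is the product of the block. An \emph{increasing product} is a product $g_{i_1}\cdots g_{i_s}$ with $i_1<\dots<i_s$ and $s\geq 0$. Its factors can be gathered into a block, unchanged, by moves that only involve the positions from $i_1$ to $i_s$. So an increasing product is the monodromy of a simple loop.

\begin{lem}\label{lem:operations}
Let $\rho\colon\pi_1\Sigma\to\Aut(\g)$ be MCG-finite. The following representations are also MCG-finite:
\begin{enumerate}
\item the restriction of $\rho$ to a connected subsurface, whose boundary curves are seen as punctures;
\item the representation into $\Aut(\fa)$ induced on a $\rho$-invariant ideal $\fa$;
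\item the Galois conjugates of $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), a pure mapping class of the subsurface has a representative that is the identity on the boundary, and this extends to $\Sigma$. For (2), write $\rho\circ\phi=x_\phi\rho_i x_\phi^{-1}$ with $\rho_i$ in a finite list. The class induced by $\rho\circ\phi$ on $\fa$ depends only on $i$ and on the ideal $x_\phi^{-1}\fa$, and $\g$ has finitely many ideals. Finally, Galois conjugation commutes with the mapping class group action.
\end{proof}

We use (1) in two ways. A block, followed by the inverse of its product, is the tuple of an MCG-finite representation of a sphere. Also, cutting the tuple of a sphere into blocks and replacing each block by its product preserves MCG-finiteness.

\begin{lem}\label{lem:twist}
Let $R$ be $\C$ or $\C[\eps]/(\eps^2)$ and let $\rho\colon\pi_1\Sigma\to\GL_D(R)$ be MCG-finite. Let $\gamma$ be a separating simple loop such that $\rho$ is irreducible (modulo $\eps$) on both sides of $\gamma$. Then a positive power of $\rho(\gamma)$ is scalar.
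\end{lem}
\begin{proof}
By Burnside's theorem and Nakayama's lemma, the image of either side spans the matrix algebra over $R$. Let $\tau$ be the Dehn twist along $\gamma$. There are $N\geq1$ and $x$ with $\rho\circ\tau^N=x\rho x^{-1}$. On one side $\rho\circ\tau^N=\rho$, so $x$ is scalar. On the other side $\tau^N$ is conjugation by $\gamma^{\pm N}$, so $\rho(\gamma)^N$ is scalar.
\end{proof}

The only scalar in $\Aut(\g)$ is the identity. So, for representations into $\Aut(\g)$, the conclusion is that $\rho(\gamma)$ has finite order.

\begin{lem}\label{lem:stall}
Let $Q_1,\dots,Q_L$ be consecutive blocks of invertible elements of a complex algebra of dimension at most $L$. Let $U_j$ be the linear span of the increasing products of entries of $Q_1,\dots,Q_j$. For some $1\leq j\leq L$, the space $U_j$ is stable under right multiplication by the group $\langle Q_j\rangle$. In particular it contains that group.
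\end{lem}
\begin{proof}
Since $\C\cdot 1=U_0\subset U_1\subset\dots\subset U_L$, there is $j$ with $U_{j-1}=U_j$. For every entry $g$ of $Q_j$, we have $U_jg=U_{j-1}g\subset U_j$, and equality holds by dimension.
\end{proof}

\subsection{Full groups and slow elements}

\begin{defn}
A subgroup of $\Aut(\g)$ is \emph{full} if it is infinite and acts irreducibly on $\g$. A block is \emph{full} if it generates a full group. An element of $\Aut(\g)$ is \emph{slow} if it has finite order and all its eigenvalues have positive real part.
\end{defn}

\begin{lem}\label{lem:full}
Let $G$ be the Zariski closure of a full group. Every non-trivial closed normal subgroup of $G$, including $G$ itself, contains $\Inn(\g)$.
\end{lem}
\begin{proof}
The Lie algebra of such a subgroup is an invariant subspace of $\ad\g\cong\g$, so it is zero or everything. For $G$ it is everything. A finite normal subgroup then commutes with the connected group $\Inn(\g)$, so it acts trivially on $\g$.
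\end{proof}

\begin{lem}\label{lem:slow}
Let $g\in\Aut(\g)$ have finite order.
\begin{enumerate}
\item If $g$ is slow, then its principal logarithm is a derivation, and $g\in\Inn(\g)$.
\item If $g$ is not slow, then $|\Tr g|\leq D-1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\lambda$, $\mu$ and $\lambda\mu$ have positive real part, then $\log(\lambda\mu)=\log\lambda+\log\mu$. This gives (1).

Since $g$ preserves the Killing form, its spectrum is invariant under complex conjugation. If $g$ is not slow, then $\Tr g\leq D-1$. Two eigenvectors with non-zero bracket give eigenvalues $\lambda,\mu,\lambda\mu$, one of which has real part at least $-1/2$. That eigenvalue either equals $1$ or belongs to a conjugate pair. In both cases $\Tr g\geq 1-D$.
\end{proof}

\begin{lem}\label{lem:jordan}
A finite subgroup $F\subset\Aut(\g)$ that acts irreducibly has order at most $5^{2D^2}$.
\end{lem}
\begin{proof}
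Use the operator norm of an $F$-invariant Hermitian metric, and let $T$ be the set of $g\in F$ with $\|g-1\|<1/2$. We recall Frobenius' argument that the elements of $T$ commute. Suppose that $a\in T$ fails to commute with some $b\in T$, and take $\|b-1\|$ minimal. The commutator $aba^{-1}b^{-1}$ is within $2\|a-1\|\|b-1\|<\|b-1\|$ of $1$, so it commutes with $a$. Then so does $bab^{-1}$. If $E$ is an eigenspace of $a$, it follows that $bE$ is $a$-invariant. As $bE$ contains no non-zero vector orthogonal to $E$, we get $bE=E$ for every $E$, a contradiction.

By Lemma~\ref{lem:slow}, the logarithms of the elements of $T$ span a commutative $F$-invariant subspace of $\ad\g$. It is zero by irreducibility, so $T=\{1\}$. The open balls of radius $1/4$ around the elements of $F$ are thus disjoint. They lie in a ball of radius $5/4$ in a real vector space of dimension $2D^2$.
\end{proof}

\subsection{Hulls}
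Chains of Zariski closed subgroups can be arbitrarily long, so we use a coarser closure operation.

\begin{defn}
The \emph{hull} $[S]$ of a subset $S\subset\Aut(\g)$ is the group of all elements that belong to $\langle S\rangle\Inn(\g)$, to the unital subalgebra of $\End(\g)$ generated by $S$, and to every finite irreducible subgroup of $\Aut(\g)$ containing $S$.
\end{defn}

Taking hulls is monotone, idempotent and compatible with conjugation, and $[\emptyset]=\{1\}$. In particular $[S]=[S']$ implies $[S\cup P]=[S'\cup P]$. The group $[S]$ is full if and only if $\langle S\rangle$ is. In that case, $[S]$ is the Zariski closure of $\langle S\rangle$ by Lemma~\ref{lem:full}.

\begin{lem}\label{lem:chain}
A chain of distinct hulls has at most $\ell=6D^2$ terms.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:jordan}, at most $1+2D^2\log_2 5$ terms lie in a finite irreducible group. Each of the others is determined by the algebra it generates and by its image in $\Aut(\g)/\Inn(\g)$. This quotient permutes the nodes of the Dynkin diagram faithfully. There are at most $D/3$ nodes, so its order is at most $2^{D^2/9}$. Hence there are at most $D^2+D^2/9$ other terms, and the total is at most $6D^2$.
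\end{proof}

\section{Examples of finite orbits with $2r+2$ punctures}\label{sec:examples}

\subsection{Overview}
In rank two, the finite orbits with six punctures are pulled back from a triangle orbifold~\cite{Dia,BM}. We pull back instead from the moduli space of $d=r+2$ unordered points on the sphere.

\subsection{The Deligne--Mostow representation}
Let $d\geq4$ and let $\Mod_{0,d}$ be the full mapping class group of the $d$-punctured sphere. It acts projectively on the first cohomology of the rank one local system with monodromy $e^{4\pi i/d}$ around each puncture. This gives an irreducible representation
\[
\beta\colon\Mod_{0,d}\to\PU(1,d-3)\subset\PGL_{d-2}\C,
\]
see~\cite{DM,McM}. For $d=4$, the image is $\mathrm{PSL}_2\Z$ and half twists are parabolic. For $d\geq5$, half twists are complex reflections with eigenvalue $\nu=-e^{\pm4\pi i/d}$, which is not real.

\begin{lem}\label{lem:DM}
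The image of $\beta$ is Zariski dense in $\PGL_{d-2}\C$.
\end{lem}
\begin{proof}
We may assume $d\geq5$. A subgroup of $\PU(1,d-3)$ that is not Zariski dense fixes a point of the closed ball or preserves a proper totally geodesic submanifold, which is complex or totally real~\cite{CG}. By irreducibility, the only possibility is that the image is conjugate into $\mathrm{PO}(1,d-3)$. This is excluded because the spectrum $(\lambda,\dots,\lambda,\lambda\nu)$, with $\lambda$ repeated at least twice, is never that of a real matrix.
\end{proof}

\subsection{The construction}

\begin{thm}\label{thm:example}
Let $r\geq 2$ and let $\Sigma$ be a sphere with $2r+2$ punctures. There is a Zariski dense MCG-finite representation $\pi_1\Sigma\to\SL_r\C$ with no central peripheral monodromy.
\end{thm}
\begin{proof}
Let $f$ be a generic rational function of degree $d=r+2$. It has $2d-2=2r+2$ simple branch values, and we take $\Sigma$ to be their complement. As the base point $x$ travels along a loop in $\Sigma$, the fibre $f^{-1}(x)$ traces out a spherical braid. This defines a homomorphism $\mu\colon\pi_1(\Sigma,x)\to\Mod_{0,d}$.

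Join $x$ to the branch values by arcs that meet only at $x$. The preimage of the $i$th arc has one component that passes through a ramification point. That component joins two points of $f^{-1}(x)$, and $\mu(c_i)$ is the half twist along it. These components form an embedded graph with vertex set $f^{-1}(x)$, which is connected because the covering is. The half twists along a spanning tree generate the braid group~\cite{Ser}, so $\mu$ is surjective. By Lemma~\ref{lem:DM}, $\beta\circ\mu$ is Zariski dense, and its peripheral monodromies are non-trivial.

The group $\pi_1\Sigma$ has finitely many subgroups of index $d$. So the mapping classes $\phi$ of $(\Sigma,x)$ that lift through $f$ to a homeomorphism $\tilde\phi$ form a subgroup of finite index. For those, $\mu\circ\phi=\tilde\phi\,\mu\,\tilde\phi^{-1}$. Hence $\beta\circ\mu$ is MCG-finite. Since $\pi_1\Sigma$ is free of finite rank, $\beta\circ\mu$ lifts to $\SL_r\C$ in finitely many ways. Any lift has the required properties.
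\end{proof}

\section{Finding many full blocks}\label{sec:spread}

\subsection{Overview}
A long tuple may owe its fullness to a few entries, with all the others lying in a small subgroup. We show that Hurwitz moves can then produce many disjoint full blocks. Finiteness of the orbit plays no role in this section.

\subsection{Conjugating along simple arcs}

\begin{lem}\label{lem:arcs}
Let $S$ be a connected surface with a base point $x\in\partial S$. Let $R$ be a punctured disc in the interior of $S$, and let $y\in\partial R$. The normal closure of $\pi_1R$ in $\pi_1(S,x)$ is generated by the subgroups $\alpha\,\pi_1(R,y)\,\alpha^{-1}$, where $\alpha$ runs over the simple arcs from $x$ to $y$ outside the interior of $R$.
\end{lem}
\begin{proof}
Let $K$ be the group that they generate. It suffices to show that $K$ contains $\alpha\,\pi_1(R,y)\,\alpha^{-1}$ for every path $\alpha$ from $x$ to $y$ outside the interior of $R$. Indeed, $K$ is then normalized by $\pi_1(S\setminus R)$ and contains $\pi_1R$, so it is normal.

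Put $\alpha$ in general position and argue by induction on the number of double points. Let $t$ be the last time at which $\alpha$ visits a double point, say $\alpha(s)=\alpha(t)$ with $s<t$. The path $\beta=\alpha|_{[0,s]}\cdot\alpha|_{[t,1]}$ has fewer double points than $\alpha$. So does the path $\alpha'$ obtained by pushing the strand through $\alpha(s)$ along $\alpha|_{[t,1]}$ and over the disc $R$. We have $\alpha'\simeq\beta\,(\partial R)^{\pm1}\beta^{-1}\alpha$, so the claim for $\alpha$ follows from the claims for $\alpha'$ and $\beta$.
\end{proof}

\subsection{Spreading the monodromy}

\begin{prop}\label{prop:spread}
Let $k\geq 1$ and $\ell=6D^2$. Let $\rho\colon\pi_1\Sigma\to\Aut(\g)$ have full image and at least $\ell^3k$ non-trivial peripheral monodromies. Then there are a non-zero ideal $\fa\subset\g$ and geometric generators for which the tuple starts with $k$ consecutive blocks, each of which preserves $\fa$ and induces a full subgroup of $\Aut(\fa)$.
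\end{prop}
\begin{proof}
Let $G$ be the Zariski closure of the image.

\emph{Step 1: a reservoir.} Gather the non-trivial entries in one string. By Lemma~\ref{lem:chain}, we can select at most $\ell$ of them that have the same hull as the whole string. Move them, unchanged, to the front. The other entries get conjugated by the selected ones, so they stay non-trivial and stay in that hull. Repeat the operation with the remaining entries. We obtain $\ell^2k$ consecutive blocks with decreasing hulls. By Lemma~\ref{lem:chain}, some $\ell k$ consecutive blocks among them have the same hull $H\neq\{1\}$. We call these blocks the \emph{reservoir} and move them, unchanged, to the front of the tuple.

Let $N$ be the smallest closed normal subgroup of $G$ containing $H$. It contains $\Inn(\g)$ by Lemma~\ref{lem:full}. If $Q$ is a block of the reservoir, then $H\subset\langle Q\rangle\Inn(\g)$, so $N$ is also the smallest closed normal subgroup containing $Q$. Let $\fa$ be a minimal non-zero $N$-invariant subspace of $\g$. It is an ideal, and $N$ induces a full subgroup of $\Aut(\fa)$.

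\emph{Step 2: extracting one block.} Suppose that the tuple has the form $(E,R_1,\dots,R_s,\dots)$ with $s\geq2$, and that:
\begin{enumerate}
\item[(a)] the entries of the string $E$ lie in $N$;
\item[(b)] the blocks $R_1,\dots,R_s$ have a common hull, which is conjugate to $H$ in $G$;
\item[(c)] the generators outside $E$, including the handle loops, generate a Zariski dense subgroup of $G$.
\end{enumerate}
This holds at the start, with $E$ empty and $s=\ell k$. Let $K\subset\Aut(\fa)$ be a subgroup that is not full. We claim that we can append to $E$ a block whose action on $\fa$ is not contained in $K$, while lowering $s$ by one and keeping (a)--(c).

Let $S$ be the complement of the disc of $E$ (a disc without punctures if $E$ is empty), and let $R\subset S$ be the disc of $R_1,\dots,R_s$. By (b) and (c), the image of the normal closure of $\pi_1R$ in $\pi_1S$ is Zariski dense in $N$. So it induces a full group on $\fa$. By Lemma~\ref{lem:arcs}, there is a simple arc $\alpha$ such that the action of $\rho(\alpha\,\pi_1R\,\alpha^{-1})$ on $\fa$ is not contained in $K$. Join $R$ to the base point along $\alpha$, and complete the resulting loops to geometric generators of $\pi_1S$. The string $E$ does not change, and the blocks $R_i$ are all conjugated by one element of $G$. So (a)--(c) still hold, and the action of some $R_i$ is now not contained in $K$.

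Move this block, unchanged, next to $E$. The blocks that it passes are conjugated by an element of their common hull, so (b) is preserved. Append $R_i$ to $E$. Another block with the same hull remains outside $E$, so the hull of the generators outside $E$ is still $G$. This gives (c) and proves the claim.

\emph{Step 3: conclusion.} Apply Step 2 repeatedly, taking for $K$ the hull in $\Aut(\fa)$ of the entries appended so far. This hull grows each time. By Lemma~\ref{lem:chain}, after at most $\ell-1$ applications the appended entries form a block that is full on $\fa$. We then start a new block in the same way. Building $k$ blocks takes at most $k(\ell-1)$ applications, so the reservoir is never exhausted.
\end{proof}

\section{Rigidity}\label{sec:rigid}

\subsection{Overview}
We extend an MCG-finite representation of a sphere to the total space of a family of punctured spheres. We show that this extension is rigid as soon as the tuple has enough full blocks.

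\subsection{The local system on the total space}\label{sec:total}
Let $\Sigma$ be a sphere with $n\geq 3$ punctures, and let $\rho\colon\pi_1\Sigma\to\Aut(\g)$ be MCG-finite with full image. The following construction is standard, see~\cite[Section~2]{LLcan} or~\cite[Section~7.3]{BM}. The stabilizer of $[\rho]$ in $\PMod(\Sigma)=\pi_1\mathcal M_{0,n}$ defines a finite \'etale cover $M\to\mathcal M_{0,n}$. Set
\[
X=M\times_{\mathcal M_{0,n}}\mathcal M_{0,n+1}=(\PP^1\times M)\setminus\Delta,
\]
where $\Delta=\Delta_1\sqcup\dots\sqcup\Delta_n$ is the union of the marked sections. By the Birman exact sequence, $\pi_1\Sigma$ is a normal subgroup of $\pi_1X$. For $\phi\in\pi_1X$, there is $\tilde\rho(\phi)\in\Aut(\g)$ such that
\[
\rho(\phi\gamma\phi^{-1})=\tilde\rho(\phi)\rho(\gamma)\tilde\rho(\phi)^{-1}\quad\text{for all }\gamma\in\pi_1\Sigma,
\]
and it is unique by Schur's lemma. So $\tilde\rho$ is a representation extending $\rho$. It defines an irreducible local system of Lie algebras $\V$ on $X$. Its determinant has order at most two because the Killing form is preserved.

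We need two deep results. We write $\End^0$ for traceless endomorphisms.

\begin{thm}\label{thm:cited}
Let $\V$ be an irreducible complex local system on a smooth connected quasi-projective variety $X$. Assume that $\det\V$ has finite order and that $H^1(X,\End^0\V)=0$.
\begin{enumerate}
\item \textup{(Mochizuki)} $\V$ underlies a polarizable complex variation of Hodge structures.
\item \textup{(Esnault--Groechenig)} If the local monodromies along the boundary of a normal crossings compactification of $X$ are quasi-unipotent, then $\V$ comes from a local system of projective modules over the ring of integers of a number field.
\end{enumerate}
\end{thm}

Part (1) follows from~\cite[Theorem~10.5]{Moc}, which deforms any local system to a polarizable variation. By rigidity, this variation is a twist of $\V$ by a character, and taking determinants shows that the character is unitary. Part (2) is~\cite[Theorem~1.1]{EG}. The cohomology group that is required to vanish there is a subspace of $H^1(X,\End^0\V)$, see~\cite[Section~2]{EG}.

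\subsection{Full blocks force rigidity}

\begin{prop}\label{prop:rigid}
Let $\Sigma$ be a punctured sphere and let $\rho\colon\pi_1\Sigma\to\Aut(\g)$ be MCG-finite. Assume that its tuple contains $m=3D^2+4$ consecutive full blocks, and that every simple closed curve has monodromy of finite order. Then $\V$ underlies a polarizable complex variation of Hodge structures, and some Galois conjugate of $\rho$ has unbounded image.
\end{prop}
\begin{proof}
We first prove that $H^1(X,\End^0\V)=0$. A class in this group is a deformation of $\tilde\rho$ with constant determinant and with values in the algebra $W=\End(\g)\otimes\C[\eps]/(\eps^2)$. Its restriction $\rho_\eps$ to the normal subgroup $\pi_1\Sigma$ is MCG-finite. We work with the tuple of $\rho_\eps$ and label the $m$ blocks
\[
P_1,\ P_2,\ Q_1,\dots,Q_{2D^2},\ P_3,\ Q'_1,\dots,Q'_{D^2},\ P_4 .
\]
Call an element of $W$ \emph{constant} if it lies in $\End(\g)$, and set $\lambda(a+\eps b)=\Tr b$. If $\lambda(xa)=0$ for every constant $a$, then $x$ is constant.

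Let $x$ be the monodromy of a simple loop with a full block on each side. We claim that
\begin{equation}\label{eq:lambda}
\lambda(x)=0.
\end{equation}
Write $x=(1+\eps z)x_0$. By Lemma~\ref{lem:twist}, some power $x^N$ is scalar. It reduces to $1$ and has constant determinant, so $x^N=1$. This means that $\sum_{j=0}^{N-1}x_0^jzx_0^{-j}=0$. Multiplying by $x_0$ and taking traces gives~\eqref{eq:lambda}.

Apply Lemma~\ref{lem:stall} to the blocks $Q_j$. For some $j$, the space $U_j$ contains the complex algebra $\mathcal A$ generated by $Q_j$. Let $u$ be the product of $P_2$. By~\eqref{eq:lambda}, with $P_1$ and $P_2$ on the two sides, we have $\lambda(uU_j)=0$. Reduction modulo $\eps$ maps $\mathcal A$ onto $\End(\g)$. Its kernel is $\eps I$ for a two-sided ideal $I$ of $\End(\g)$, and $I\neq\End(\g)$ because $\lambda(u\mathcal A)=0$. So $I=0$, and $\mathcal A$ is the graph of a derivation of $\End(\g)$. This derivation is inner, so after conjugating the deformation we may assume that $\mathcal A=\End(\g)$.

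It follows that $u$ is constant. If $g$ is any entry located after $Q_j$, then~\eqref{eq:lambda} gives $\lambda(uU_jg)=0$, so $g$ is constant too. In particular, the product $u'$ of $P_3$ and all the blocks $Q'_i$ are constant. By Lemma~\ref{lem:stall}, the increasing products $w$ of entries of the blocks $Q_i'$ span $\End(\g)$. If $g$ is any entry located before $P_3$, then $\lambda(gu'w)=0$ by~\eqref{eq:lambda}, with $P_3$ and $P_4$ on the two sides. So these entries are also constant, and $\rho_\eps=\rho$. The cocycle of the deformation now vanishes on the normal subgroup $\pi_1\Sigma$, so its values commute with $\rho(\pi_1\Sigma)$. They are scalar and traceless, hence zero.

Theorem~\ref{thm:cited}(1) now gives the variation of Hodge structures. Choose a normal crossings compactification of $X$ that maps to $\overline{\mathcal M}_{0,n+1}$. A loop around a boundary divisor is a product of powers of commuting Dehn twists. Simple closed curves have monodromy of finite order, so a power of each twist fixes $\rho$ itself and lies in the kernel of $\tilde\rho$. Thus the local monodromies at infinity have finite order, and Theorem~\ref{thm:cited}(2) applies. A group of automorphisms of a lattice over a ring of integers is finite if it is bounded under every complex embedding. Since $\rho$ has infinite image, one of its Galois conjugates is unbounded.
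\end{proof}

\section{A trace inequality for variations of Hodge structures}\label{sec:hodge}

\subsection{Overview}
We keep the setting of Section~\ref{sec:total} and prove the following inequality.

\begin{prop}\label{prop:hodge}
Let $\rho\colon\pi_1\Sigma\to\Aut(\g)$ be an MCG-finite representation of a punctured sphere whose image is full and unbounded. Assume that the peripheral monodromies $g_1,\dots,g_n$ have finite order, and that $\V$ underlies a polarizable complex variation of Hodge structures. Then
\[
\sum_{j=1}^n\big(D-|\Tr g_j|\big)\leq 2\pi D\Big(\frac{D^2}{4}+1\Big).
\]
In particular, at most $\frac52D^3$ of the $g_j$ are not slow.
\end{prop}

The flat bundle can be extended across the punctures in many ways. When the punctures are in general position, all these extensions are close to semistable. We test them against two subbundles whose ranks differ by one.

\subsection{The Higgs field}
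Let $\theta$ be the Higgs field of $\V$. It is not zero, because otherwise the Hodge metric would be flat and $\rho$ would be bounded. Let $\W\subset\End\V$ be the local system of derivations. The map $\ad$ identifies it with $\V$ as a local system.

\begin{lem}\label{lem:higgs}
$\W$ is a subvariation of $\End\V$, and $\theta$ takes values in its Hodge component of degree $-1$.
\end{lem}
\begin{proof}
The Lie bracket is a flat section $t$ of $\V^\vee\otimes\V^\vee\otimes\V$, and $\W$ is its annihilator. By the theorem of the fixed part (\cite[Theorem~7.22]{Sch}, see~\cite[Section~1]{Del} for complex variations), the Hodge components $t^p$ of $t$ are flat. So they are fixed by the Zariski closure of the monodromy, which contains $\Inn(\g)$. Therefore $\W$ is the common annihilator of the $t^p$, which is compatible with the Hodge decomposition. Decomposing $\nabla t^p=0$ into types gives $\theta\cdot t^p=0$ for all $p$.
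\end{proof}

Let $\cW=\W\otimes\cO_X$, with Hodge filtration $F^\bullet$. We view $\theta$ as a non-zero holomorphic map $T_X\to\gr_F^{-1}\cW$.

\subsection{Extensions across the punctures}
Choose $N\geq 1$ with $g_j^N=1$ for all $j$, and regard $\PP^1\times M$ as an orbifold with cone order $N$ along $\Delta$. If $z$ is a local equation of $\Delta_j$, then $z^{1/N}$ is an orbifold coordinate. In such a chart the monodromy is trivial, so the variation extends across the divisor~\cite[Corollary~4.11]{Sch}. Thus $\cW$, $F^\bullet$ and $\theta$ are holomorphic on the orbifold.

An orbifold bundle $S$ has local frames along $\Delta_j$ made of eigenvectors $e$ for the cyclic group. For each of them, $z^\alpha e$ is invariant for a unique $\alpha\in[0,1)$. These numbers are the \emph{weights} of $S$ along $\Delta_j$. For $c\in[0,1)^n$, let $S_c$ be the sheaf of invariant sections that are $O(|z|^{c_j})$ along each $\Delta_j$. It is an ordinary vector bundle with local frames $z^{c_j+\{\alpha-c_j\}}e$, where braces denote the fractional part. The same definitions apply to an orbifold bundle on a fibre $\PP^1$, and there
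\begin{equation}\label{eq:degree}
\deg S_c=\deg S-\sum_{j=1}^n\ \sum_{\alpha}\big(c_j+\{\alpha-c_j\}\big).
\end{equation}
The inner sum runs over the weights at the $j$th puncture, with multiplicity, and $\deg S$ is the orbifold (or parabolic) degree.

The bundle $\cW$ has degree zero on fibres, and $\cW_c$ carries a flat connection with logarithmic poles along $\Delta$. The numbers $e^{2\pi i\alpha}$, for $\alpha$ a weight of $\cW$ along $\Delta_j$, are the eigenvalues of $g_j$. Signs do not matter here because the spectrum is symmetric.

There are only finitely many bundles $\cW_c$. By semicontinuity, we can fix a fibre $C\cong\PP^1$ near which their splitting types are constant, and along which $\theta$ is not identically zero. Consider the exact sequence
\[
0\to T_C(-\Delta)\to T_{\PP^1\times M}(-\log\Delta)|_C\to\cO^{\,n-3}\to0 .
\]
Its connecting map is the Kodaira--Spencer map, which is an isomorphism because $M\to\mathcal M_{0,n}$ is \'etale. So the middle term has no cohomology, which means that
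\begin{equation}\label{eq:tangent}
T_{\PP^1\times M}(-\log\Delta)|_C\cong\cO(-1)^{n-2}.
\end{equation}

The next lemma is a case of~\cite[Theorem~1.3.4]{LLgeo}. We include the proof, which is short in genus zero.

\begin{lem}\label{lem:gap}
Write $\cW_c|_C=\bigoplus_p\cO(a_p)$ with $a_1\geq\dots\geq a_D$. Then $a_p-a_{p+1}\leq1$ for all $p$. Consequently, every orbifold subbundle $S\subset\cW|_C$ of rank $s$ satisfies
\[
\deg S_c-\frac sD\deg\cW_c|_C\leq\frac{D^2}8 .
\]
\end{lem}
\begin{proof}
Suppose that $a_p\geq a_{p+1}+2$. Since the splitting type is locally constant, $\cO(a_1)\oplus\dots\oplus\cO(a_p)$ extends to a subbundle $E\subset\cW_c$ on a neighbourhood of $C$. The connection induces an $\cO$-linear map $E\to(\cW_c/E)\otimes\Omega^1(\log\Delta)$. By~\eqref{eq:tangent}, the summands of the target on $C$ have degree less than $a_p$, so this map vanishes on $C$. Then $E|_C$ is preserved by the connection, which contradicts the irreducibility of $\rho$.

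The left-hand side of the inequality is therefore at most
\[
\sum_{p\leq s}a_p-\frac sD\sum_{p\leq D}a_p=\frac1D\sum_{p\leq s<q}(a_p-a_q)\leq\frac1D\sum_{p\leq s<q}(q-p)=\frac{s(D-s)}2\leq\frac{D^2}8.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:two}
There are orbifold subbundles $S\subset S'$ of $\cW|_C$ such that $S'/S$ has rank one, $\deg S\geq0$ and $\deg S'\geq-1$.
\end{lem}
\begin{proof}
Take $S=F^0\cW|_C$. The Higgs bundle $\gr_F\cW|_C$ is polystable of degree zero~\cite{Sim}, and $\bigoplus_{p<0}\gr^p_F$ is a Higgs subbundle. Hence $\deg S\geq0$.

Logarithmic vector fields lift to invariant holomorphic vector fields in the orbifold charts. By~\eqref{eq:tangent}, $\theta$ thus gives a non-zero map $\cO(-1)^{n-2}\to(\gr_F^{-1}\cW|_C)_0$. Choose a summand on which it is non-zero, and let $A\subset\gr_F^{-1}\cW|_C$ be the orbifold line subbundle that contains its image. By~\eqref{eq:degree}, $\deg A\geq\deg A_0\geq-1$. Let $S'$ be the preimage of $A$ in $F^{-1}\cW|_C$.
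\end{proof}

\subsection{Proof of Proposition~\ref{prop:hodge}}
For an orbifold subbundle $S\subset\cW|_C$ of rank $s$ and for $t\in[0,1)$, set
\[
\varphi_{S,j}(t)=\frac sD\sum_\beta\{\beta-t\}-\sum_\alpha\{\alpha-t\},
\]
where $\beta$ and $\alpha$ run over the weights of $\cW$ and of $S$ at the $j$th puncture. This is a step function with mean zero. By~\eqref{eq:degree} and Lemma~\ref{lem:gap}, we have $\deg S+\sum_j\varphi_{S,j}(c_j)\leq D^2/8$ for all $c$. The $c_j$ can be chosen independently, so
\begin{equation}\label{eq:max}
\sum_j\max\varphi_{S,j}\leq\frac{D^2}8-\deg S .
\end{equation}
Write $\widehat\varphi=\int_0^1\varphi(t)e^{2\pi it}\,dt$. If $\varphi$ is real with mean zero, then
\[
|\widehat\varphi|=\Big|\int_0^1(\max\varphi-\varphi(t))\,e^{2\pi it}\,dt\Big|\leq\max\varphi .
\]
Now take $S\subset S'$ from Lemma~\ref{lem:two}, and let $\alpha_j$ be the weight of $S'/S$ at the $j$th puncture. Since $\int_0^1\{\alpha-t\}e^{2\pi it}\,dt=\frac{i}{2\pi}e^{2\pi i\alpha}$, we have
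\[
\widehat\varphi_{S',j}-\widehat\varphi_{S,j}=\frac i{2\pi}\Big(\frac{\Tr g_j}D-e^{2\pi i\alpha_j}\Big).
\]
Applying~\eqref{eq:max} to both subbundles gives
\[
\frac1{2\pi}\sum_j\Big(1-\frac{|\Tr g_j|}D\Big)\leq\sum_j\big(\max\varphi_{S,j}+\max\varphi_{S',j}\big)\leq\frac{D^2}4+1 .
\]
This is the desired inequality. The last assertion follows from Lemma~\ref{lem:slow}(2), because $2\pi D(D^2/4+1)\leq\frac52D^3$ when $D\geq3$.\qed

\section{Products that are not slow}\label{sec:galois}

\subsection{Overview}
Slow monodromy cannot be excluded by Hodge theory alone: Deroin--Tholozan representations are non-unitary variations of Hodge structures with any number of punctures in any position (see~\cite[Section~7.3]{BM}). We exclude it by arithmetic. The statement is purely about groups.

\subsection{The Galois action}

\begin{prop}\label{prop:galois}
Let $L=\lfloor D^8/12\rfloor$, let $Q_1,\dots,Q_L$ be consecutive full blocks in $\Aut(\g)$, and let $u\in\Aut(\g)$. There is an increasing product $w$ of entries of these blocks such that $uw$ is not slow.
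\end{prop}
\begin{proof}
Let $\mathcal S$ be the finite set of all products $uw$, and assume that its elements are all slow. It contains $u$, and $ug$ for every entry $g$. So $u$ and all the entries lie in $G=\Inn(\g)$ by Lemma~\ref{lem:slow}. Since the blocks are full, $\g$ is simple and each block generates a Zariski dense subgroup of the simple adjoint group $G$.

\emph{Step 1: a polynomial relation on $\mathcal S$.} Let $N$ be the least common multiple of the orders of the elements of $\mathcal S$. We choose $\sigma\in\Aut(\C)$ and $e\in\{2,4\}$ as follows.
\begin{itemize}
\item If $4\mid N$, then $1+N/2$ is a unit modulo $N$. Let $\sigma$ act on $N$th roots of unity by $\zeta\mapsto\zeta^{1+N/2}=\pm\zeta$, and let $e=2$.
\item If $4\nmid N$, let $\sigma$ act by $\zeta\mapsto\zeta^2$ on the $N$th roots of unity of odd order, and let $e=4$.
\end{itemize}
In both cases $\sigma(\zeta)^2=\zeta^e$ for every $N$th root of unity $\zeta$. So the function
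\[
f(x)=\Tr\big(\sigma(x)^2\big)-\Tr(x^e)
\]
vanishes on $\mathcal S$.

\emph{Step 2: the relation extends to cosets.} The map $x\mapsto(x^{\otimes e},\sigma(x)^{\otimes2})$ is a homomorphism of abstract groups. Its image spans an algebra of dimension at most
\[
\binom{D^2+3}4+\binom{D^2+1}2\leq L,
\]
and $f$ comes from a linear form on this algebra. Apply Lemma~\ref{lem:stall} in this algebra, and let $j$ be the resulting index. Fix $x\in\mathcal S$ and write $x=uw_1w_2$, where $w_1$ involves the blocks up to $Q_j$ and $w_2$ involves the later ones. The linear form $a\mapsto f(uaw_2)$ vanishes on $U_j$, which contains $w_1\langle Q_j\rangle$. Therefore
\[
f(xy)=0\quad\text{for all }y\in\Lambda=w_2^{-1}\langle Q_j\rangle w_2 .
\]
Let $H\subset G\times G$ be the Zariski closure of $\{(y,\sigma(y)):y\in\Lambda\}$. Then
\begin{equation}\label{eq:relation}
\Tr\big((\sigma(x)y')^2\big)=\Tr\big((xy)^e\big)\quad\text{for all }(y,y')\in H .
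\end{equation}

\emph{Step 3: the contradiction.} The group $H$ maps onto both factors. By Goursat's lemma, it is either $G\times G$ or the graph of an automorphism of $G$. The first case contradicts~\eqref{eq:relation}, because $\Tr(y^e)$ is not constant on $G$. So $H=\{(y,aya^{-1}):y\in G\}$ for some $a\in\Aut(\g)$. Set $z=a^{-1}\sigma(x)ax^{-1}\in G$. After a change of variable,~\eqref{eq:relation} reads
\begin{equation}\label{eq:final}
\Tr\big((zy)^2\big)=\Tr(y^e)\quad\text{for all }y\in G .
\end{equation}

Suppose that $e=4$. Restrict~\eqref{eq:final} to a non-trivial cocharacter of $G$, whose highest weight on $\g$ is some $p>0$. We get an equality between Laurent polynomials of degree at most $2p$ on the left and exactly $4p$ on the right. This is absurd.

Suppose that $e=2$. Since $\Tr(y^2)$ is a non-constant class function, the elements $z$ satisfying~\eqref{eq:final} form a proper closed normal subgroup of $G$. So $z=1$, and $\sigma(x)$ is conjugate to $x$. This holds for every $x\in\mathcal S$. If $\zeta$ is an eigenvalue of $x$, then $\sigma(\zeta)=\pm\zeta$ is an eigenvalue too. Both have positive real part, so $\sigma(\zeta)=\zeta$, that is, $\zeta^{N/2}=1$. Hence every element of $\mathcal S$ has order dividing $N/2$, contrary to the definition of $N$.
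\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Overview}
We first bound the number of punctures for representations with full image, and then deduce Theorems~\ref{A} and~\ref{B}.

\subsection{Representations with full image}

\begin{thm}\label{thm:full}
Let $\Sigma$ have any genus. An MCG-finite representation $\rho\colon\pi_1\Sigma\to\Aut(\g)$ with full image has fewer than $50D^{17}$ non-trivial peripheral monodromies.
\end{thm}
\begin{proof}
Recall that $\ell=6D^2$, $m=3D^2+4$ and $L=\lfloor D^8/12\rfloor$. Set
\[
B=\lfloor 5D^3/2\rfloor,\qquad k=2\ell m+(B+1)(L+1)+1 .
\]
We have $\ell^3k\leq50D^{17}$. Indeed, once the floor signs are removed, $\ell^3k/D^{17}$ decreases with $D$ and is less than $50$ at $D=3$.

Assume that $\rho$ has at least $50D^{17}$ non-trivial peripheral monodromies. Proposition~\ref{prop:spread} gives $k$ consecutive blocks that are full on an ideal $\fa$. Restrict $\rho$ to the disc of these blocks and replace $\g$ by $\fa$. This preserves MCG-finiteness by Lemma~\ref{lem:operations}, and can only lower the constants. So we may assume that $\Sigma$ is a sphere and that the tuple starts with $k$ consecutive full blocks.

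We will form new tuples by the following \emph{contraction}. Choose disjoint strings of consecutive blocks among the first $k-1$. In each string, choose an increasing product whose factors include the whole first block. Call these products $h_1,\dots,h_s$, in order. Move the unused entries of the first $k-1$ blocks to the end of the tuple, without changing the other entries. The tuple is then cut into $s+1$ blocks, with products
\[
\big(h_1,\dots,h_s,(h_1\cdots h_s)^{-1}\big).
\]
This is the tuple of an MCG-finite representation of a smaller sphere. Each of its punctures stands for a disc of $\Sigma$ that contains a full block; for the last one, this is the $k$th block. By Lemma~\ref{lem:twist}, every simple closed curve on the smaller sphere, peripheral or not, has monodromy of finite order.

We first use the initial $2\ell m$ blocks, grouped in consecutive pairs. Let $(Q,Q')$ be such a pair, let $u$ be the product of $Q$, and let $K$ be a subgroup that is not full. Either $u\notin K$, or $ug\notin K$ for some entry $g$ of $Q'$. So each pair provides a product outside any given hull that is not full. By Lemma~\ref{lem:chain}, at most $\ell$ pairs suffice to obtain products that generate a full group. Doing this $m$ times, we get products $h_1,\dots,h_p$ that form $m$ consecutive full blocks. Proposition~\ref{prop:rigid} applies to the contraction along them. After replacing $\rho$ by a Galois conjugate, which preserves all our assumptions, we may therefore assume that $\langle h_1,\dots,h_p\rangle$ is unbounded.

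Next, divide the following $(B+1)(L+1)$ blocks into $B+1$ strings of $L+1$ blocks. Apply Proposition~\ref{prop:galois} to each string, with $u$ the product of its first block. We obtain products $h_{p+1},\dots,h_{p+B+1}$, none of which is slow.

Finally, contract along $h_1,\dots,h_{p+B+1}$. The resulting representation has full and unbounded image, and satisfies the hypotheses of Proposition~\ref{prop:rigid}. So its local system underlies a polarizable complex variation of Hodge structures. By Proposition~\ref{prop:hodge}, at most $B$ of its peripheral monodromies are not slow. We have exhibited $B+1$ of them, a contradiction.
\end{proof}

\subsection{The general case}

\begin{thm}\label{thm:general}
Let $\rho\colon\pi_1\Sigma\to\GL_r\C$ be MCG-finite, let $H$ be the Zariski closure of its image, and let $\fs$ be the quotient of the Lie algebra of $H$ by its solvable radical. At most $50(\dim\fs)^{17}$ peripheral monodromies act non-trivially on $\fs$.
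\end{thm}
\begin{proof}
We may assume $\fs\neq0$. If $\rho\circ\phi=x\rho x^{-1}$, then $x$ normalizes $H$ and induces an automorphism of $\fs$. So the induced representation $\pi_1\Sigma\to\Aut(\fs)$ is MCG-finite. The Zariski closure of its image contains $\Inn(\fs)$. Hence $\fs$ is a direct sum of invariant ideals $\g_j$ on each of which the image is full. By Lemma~\ref{lem:operations} and Theorem~\ref{thm:full}, the number of peripheral monodromies acting non-trivially is at most $\sum_j50(\dim\g_j)^{17}\leq50(\dim\fs)^{17}$.
\end{proof}

\begin{cor}\label{cor:dense}
Let $G$ be a non-trivial connected semisimple complex algebraic group, and let $\rho\colon\pi_1\Sigma\to G$ be Zariski dense and MCG-finite. Then $\rho$ has at most $50(\dim G)^{17}$ non-central peripheral monodromies, and the genus of $\Sigma$ is less than $(\dim G)^2$.
\end{cor}
\begin{proof}
Compose $\rho$ with the adjoint representation, whose kernel is the centre of $G$. The first assertion follows from Theorem~\ref{thm:general}. The composition has rank $\dim G$ and infinite image, so the second assertion is the theorem of Landesman--Litt~\cite[Theorem~1.2.1]{LLcan}.
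\end{proof}

\end{document}
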